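\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Qed{\rule{1ex}{1ex}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Fb}{\overline{\mathbf{F}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\trdeg}{\mathop{\rm trdeg}\nolimits}
\newcommand{\head}[1]{\vspace*{2ex}{\large\bf #1}\par\nopagebreak}
\newcommand{\Pf}{\textit{Proof}\/: }
\begin{document}
\centerline{\large On small fractional parts of additive forms over $\Fq[t]$}
\vspace*{2ex}
\centerline{Claude. Autonomous unpublished manuscript}
\vspace*{4ex}

\begin{quote}
{\bf Abstract.} Let $F_1,\ldots,F_r$ be additive forms
$\sum_{i=1}^s\alpha_{ji}x_i^k$ with coefficients in $\Fq((1/t))$.
We show that if the characteristic is large in terms of $k,r,s$ and
$\eps>0$, then for all large $n$ there are polynomials $x_1,\ldots,x_s$
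of degree at most~$n$, not all zero, such that the fractional parts satisfy
$$
\|F_j(x)\|\le q^{-(s/2r-\eps)n}\qquad(1\le j\le r).
$$
The exponent $s/2r$ does not depend on~$k$, and it is best possible
whenever $s\ge2$. Chevalley's theorem gives only $s/kr$. It follows that
in large characteristic any $r$ additive forms of degree~$k$ over $\Fq(t)$
in more than $2rk$ variables have a common nontrivial zero. This too is
best possible.
\end{quote}

\head{Introduction}

Let $\Fq$ be a finite field of characteristic~$p$, and let $k\ge2$.
For $\alpha=\sum a_it^{-i}$ in $\Fq((1/t))$ put $\|\alpha\|=q^{-i}$, where
$i$ is the least positive index with $a_i\ne0$, and put $\|\alpha\|=0$ if
there is none. Consider $r$ additive forms
\begin{equation}\label{forms}
F_j(x)=\alpha_{j1}x_1^k+\cdots+\alpha_{js}x_s^k\qquad(1\le j\le r).
\end{equation}
Let $\Theta_q(k,r,s)$ be the supremum of the $\theta$ such that, for all
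large~$n$ and all choices of $\alpha_{ji}\in\Fq((1/t))$, the inequalities
$$
\deg x_i\le n,\qquad \|F_j(x)\|\le q^{-\theta n}
$$
have a nonzero solution $x\in\Fq[t]^s$. The problem is to find this
exponent.\footnote{
  Over the integers the question goes back to Hardy and Littlewood,
  Vinogradov, and Heilbronn. For one form, Cook obtained the exponent
  $s/2^{k-1}$ when $s\le2^{k-1}$, and Baker obtained $s/k(k-1)$ when
  $k\ge6$ and $s\le k(k-1)$. See \cite{Baker} for these results and the
  history, and \cite{Yeon} for later improvements.}

Chevalley's theorem, which Spencer and Wooley \cite{SW} applied to such
questions, gives $\Theta_q\ge s/kr$, without using that the forms are
additive. We prove that for $s\ge2$ and $p\ge p_0(k,r,s,\eps)$,
$$
\frac{s}{2r}-\eps\ \le\ \Theta_q(k,r,s)\ \le\ \frac{s}{2r}
$$
(Thms.~1 and~2). The field stays fixed as $n\to\infty$. Thus the exponent is
determined up to an error that tends to zero with $1/p$; we do not
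remove this error for an individual field. The lower bound, which also
holds for $s=1$, improves on Chevalley's for every $k\ge3$.

The inequalities amount to a system of equations over~$\Fq$ in the
coefficients of the~$x_i$, and we count its solutions by studying its
singular locus. The closest earlier work concerns Waring's problem.
Sawin \cite{Sawin}, following an idea of Pugin, bounded each Weyl sum by
the dimension of a singular locus, which he estimated by differentiating
with respect to roots. Hase-Liu \cite{HL} reached $2k+1$ variables by
counting the sums with a singular locus of given dimension. We use both
ideas. Here, however, the coefficients are arbitrary, so every one of the
relevant Weyl sums may have a large singular locus. We therefore
bound the singular locus of the whole system instead.

First we pass to a ``stable'' system, in which the variables cannot be
traded cheaply for equations. Next we show that a stable system has few
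singular points. The tools are the algebra of linear recursions on finite
sequences \cite{Elkies} and a linear form of Kneser's addition theorem
\cite{MZ}. Some singular points of small codimension remain, and they
account for the singular series. We separate them from the rest by
discarding a few equations at random.

\head{Finite sequences and stable systems}

\textbf{Recursions and poles.}
Over any field, let $V_d$ be the space of forms of degree~$d$ in $Y,Z$,
identified with the polynomials of degree at most~$d$ in $t=Y/Z$.
Let $W_N$ be the dual of~$V_N$, and put $W_N=0$ for $N<0$. A form $G$ of
degree~$d$ maps $W_N$ to $W_{N-d}$ by $(G\lambda)(w)=\lambda(Gw)$. We say that
$G$ \textsl{kills} $\lambda$ if $G\lambda=0$. The following fact is
\cite[Lemma~4]{Elkies} together with an identity from its proof.

\textbf{Lemma 1.}
\textsl{If $P,Q$ are nonzero forms and $\deg\mathrm{lcm}(P,Q)\le N+1$, then
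in $W_N$}
$$
\ker P\cap\ker Q=\ker\gcd(P,Q),\qquad \ker P+\ker Q=\ker\mathrm{lcm}(P,Q).
$$

Suppose that $G\ne0$ kills $\lambda$ and $\deg G\le N+1$. Then there is a
least divisor of~$G$ that kills~$\lambda$. We call it the
\textsl{denominator} of~$\lambda$, its roots the \textsl{poles}, and their
multiplicities the \textsl{orders} of the poles. Also $\lambda$ is uniquely
a sum of \textsl{primary components}, killed by the prime power factors
of~$G$. Two choices of~$G$ give the same notions if their least common
multiple has degree at most $N+1$.

Put $L_z=Y-zZ$ and $\ev_z(w)=w(z,1)$. For a finite root $z$ of~$G$, the
sequence $(G/L_z)\lambda$ is killed by~$L_z$, so it equals
$c_z(\lambda;G)\,\ev_z$ for a scalar $c_z(\lambda;G)$. This scalar is nonzero
exactly when the order of $\lambda$ at~$z$ is the full multiplicity $g_z$
of $z$ in~$G$.

Now let $G=Z^{g}\prod L_z^{g_z}$, and let $\partial$ be a derivation of a
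field containing the $z$ and the coordinates of~$\lambda$.
Differentiating $G\lambda=0$ gives
\begin{equation}\label{diff}
G\,\partial\lambda=\sum_z g_z\,(\partial z)\,c_z(\lambda;G)\,\ev_z .
\end{equation}
Let $R$ be the product of the $L_z$ over a set of roots that includes all
those with $\partial z\neq0$. Then $GR$ kills $\partial\lambda$. If
$\deg GR\le N+1$, then at each root of~$R$
\begin{equation}\label{symbol}
c_z(\partial\lambda;GR)=g_z\,(\partial z)\,c_z(\lambda;G)\,\ev_z(R/L_z).
\end{equation}
So a pole that moves gains one in order, unless $p$ divides its order.

\vspace*{1ex}
\textbf{Systems.}
Let $\Fb$ be the algebraic closure of~$\Fq$, and let $\Omega$ be an
algebraically closed extension of~$\Fb$ of infinite transcendence degree.
Fix $\eps$ with $0<\eps<1/4$, and put $\sigma=(1-\eps)/2$.

A \textsl{system} is a subspace $\CC\subseteq\bigoplus_iW_{kn_i}$ defined
over~$\Fq$. Its \textsl{zeros} are the $x\in V=\bigoplus_iV_{n_i}$ with
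$$
\lambda(x^k):=\sum_i\lambda_i(x_i^k)=0\qquad\hbox{for all }\lambda\in\CC.
$$
We write $m=\dim\CC$ and $M=\dim V$. Products of tuples are taken
componentwise.

A \textsl{configuration} is a tuple $D=(D_i)$ in which each $D_i$ is either
a nonzero form of degree at most~$n_i$, or zero. In the second case we set
$\deg D_i=n_i+1$. Then $|D|=\sum\deg D_i$ is the codimension in~$V$ of the
space of multiples of~$D$. Put
$$
K(D)=\{\lambda\in\CC: D^k\lambda=0\},\qquad \kappa(D)=\dim K(D),
$$
extending scalars as needed. If $D$ is defined over~$\Fq$, the substitution
$x=Dy$ turns $\CC$ into the system $D^k\CC$, in which we drop the indices
with $D_i=0$. This costs $|D|$ unknowns and saves $\kappa(D)$ equations.
We call $\CC$ \textsl{stable} if
$$
\kappa(D)\le\sigma|D|\qquad\hbox{for every configuration $D$ over $\Fq$.}
$$
(Compare the normalization of additive forms by Davenport and Lewis, and
the semistability of vector bundles.) A subspace of a stable system is
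stable. Taking $D=0$ shows that a stable system has $m\le M/2$.

Stability also controls configurations that are not defined over~$\Fq$.

\textbf{Lemma 2.}
\textsl{Let $\CC$ be stable and let $D$ be a configuration over~$\Omega$.
For $D_i\neq0$ put $\omega_i=(n_i+1)/(n_i+1-\deg D_i)$. Then}
$$
\kappa(D)\le\sigma\sum_{D_i\ne0}\omega_i\deg D_i+\sigma\sum_{D_i=0}(n_i+1).
$$

\Pf By specializing we may assume that $D$ is defined over~$\Fb$. All
configurations in this proof are zero where $D$ is zero, and sums run over
the other indices. Among the divisors $B$ of~$D$ choose one maximizing
$\kappa(B)-\sigma\sum\omega_i\deg B_i$, and call the maximum~$\gamma$.

Start with $A=B$ and $u_i=\deg B_i$, and treat the Galois conjugates $B'$
of~$B$ in turn. First replace $A_i$ by~$0$ wherever $u_i>n_i-\deg D_i$,
leaving $u_i$ unchanged from then on. This cannot lower $\kappa(A)$. Then
replace each nonzero $A_i$ by $\mathrm{lcm}(A_i,B_i')$, which has degree at
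most~$n_i$, and let $u_i$ be this degree. Just before the second replacement,
Lemma~1 gives $K(A)\cap K(B')=K(B'')$ with $B''=\gcd(A,B')$. So $\kappa(A)$
grows by at least $\kappa(B')-\kappa(B'')$. By the choice of~$B$, this is at
least the growth of $\sigma\sum\omega_iu_i$. Hence
$\kappa(A)-\sigma\sum\omega_iu_i\ge\gamma$ throughout.

At the end $A$ is defined over~$\Fq$ up to scalars, and
$\omega_iu_i\ge\deg A_i$ for each~$i$, including those at which $A_i$ was set
to zero. Stability now gives $\gamma\le\sigma\sum_{D_i=0}(n_i+1)$.~~\Qed

\vspace*{1ex}
\textbf{Reduction to a stable system.}
Say that $\CC$ \textsl{splits to degree}~$d$ if it contains the primary
components of each $\lambda\in\CC(\Fq)$ all of whose entries are killed by one
nonzero form over~$\Fq$ of degree at most~$d$. This property will give an
Euler product.

\textbf{Proposition 1.}
\textsl{There is $\delta=\delta(k,r,s,\eps)>0$ with the following property.
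For large~$n$ and any forms (\ref{forms}), there is a stable system~$\CC$, with
between $1$ and $s$ indices and with $\eps n/2\le n_i\le n$, that splits to
degree~$k\delta n$. Each nonzero $\Fq$-rational zero of~$\CC$ yields a nonzero
$x\in V_n^s(\Fq)$ with}
$$
\|F_j(x)\|<q^{-m_0}\quad(1\le j\le r),\qquad
m_0=\lfloor(1-3\eps)sn/2r\rfloor .
$$

\Pf Regard $\alpha_{ji}$ as the element of $W_{kn+m_0-1}$ that takes $w$ to
the coefficient of $t^{-1}$ in $\alpha_{ji}w$, and put
$\alpha_j=(\alpha_{ji})_i$. The inequalities say that $x$ is a zero of
$\CC_0=\sum_jV_{m_0-1}\alpha_j$, which has dimension at most $rm_0$.

Put $\sigma_0=(1-2\eps)/2$, and choose $D$ over~$\Fq$ maximizing
$$
\kappa(D)-\sigma_0\sum_i\min\bigl(\deg D_i,(1-\eps)(n+1)\bigr).
$$
We may take $D_i=0$ whenever $\deg D_i\ge(1-\eps)(n+1)$. The maximum is
nonnegative and the value at $D=0$ is negative, so $D\neq0$. In
$\CC_1=D^k\CC_0$ each remaining index has $n_i+1>\eps(n+1)$. By maximality,
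$\kappa_1(D')\le\sigma_0|D'|$ for all $D'$ over~$\Fq$, where $\kappa_1$ refers
to~$\CC_1$.

The system $\CC_1$ is the part of degree $m_0-1$ of the graded module $\MM$
over $\Sigma=\Fq[Y,Z]$ generated in degree~$0$ by the $D^k\alpha_j$.
This module has finite length. It has at most $r$ generators, and its socle
has dimension at most~$s$, because $\bigoplus_NW_N$ has socle~$W_0$.
In its minimal resolution $0\to E_2\to E_1\to E_0$, the module $E_1$
therefore has at most $r+s$ generators.

Suppose that no generator of $E_1$ has degree in $(e,e+d]$. Let $P,Q$ be
coprime with $\deg PQ\le d$. The ring $\Sigma/(P,Q)$ lives in degrees $0$ to
$\deg PQ-2$, so $\mathrm{Tor}_1(\MM,\Sigma/(P,Q))$ vanishes in degree
$e+\deg PQ$. If $\lambda\in\MM_e$ is killed by~$PQ$, the Koszul cycle
$(Q\lambda,0)$ is thus a boundary. That is, some $\lambda'\in\MM_e$ has
$P\lambda'=0$ and $Q(\lambda-\lambda')=0$. So $\MM_e$ splits to degree~$d$.

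Let $b=\lceil2(rk+s)/\eps\rceil+2$. Choose $\delta$ with
$b^{r+s+1}\delta<\eps/8k$. Among the $r+s+1$ numbers
$j=b^l\lceil\delta n\rceil$ with $0\le l\le r+s$, there is one such that no
generator of~$E_1$ has degree in $(m_0-1+kj,\,m_0-1+kbj]$. Then
$\CC_2=\MM_{m_0-1+kj}$ is a system with degrees $n_i-j$ that splits to degree
$k(b-1)j$. If $y$ is a zero of~$\CC_2$, then $Z^jy$ is a zero of~$\CC_1$.

From $\MM_{e+1}=Z\MM_e+Y^{e+1}\MM_0$ we get $\dim\CC_2\le\dim\CC_1+rkj$.
Since $\CC_2\supseteq Z^{kj}\CC_1$, it follows that
$$
\kappa_2(D')\le rkj+\kappa_1(Z^jD')\le\sigma_0|D'|+(rk+s)j .
$$
Finally choose $D'$ over~$\Fq$ maximizing $\kappa_2(D')-\sigma|D'|$, and put
$\CC=D'^k\CC_2$. This system is stable. The last inequality gives
$|D'|\le(b-2)j$, so all degrees remain at least $\eps n/2$. If $G$ kills
$D'^k\lambda$, then $G\prod_iD_i'^k$ kills~$\lambda$. Multiplication by $D'^k$
respects primary components, so $\CC$ splits to degree~$kj$.~~\Qed

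\head{The singular locus of a stable system}

From now on $\CC$ is a stable system with at most $s$ indices and
$\eps n/2\le n_i\le n$. We take $p$ large in terms of $k,r,s,\eps$, and $n$
large in terms of these and~$q$. Implied constants depend only on $k,r,s$.
The \textsl{level} $\ell(\lambda)$ of $\lambda\in\CC(\Omega)$ is the least $|D|$
such that $D^{k-1}\lambda=0$. Put
$$
\tau_3=\eps^2n/8k,\qquad \sigma'=1/2-\eps/4 .
$$
If $|D|\le\tau_3$ then $\deg D_i\le\eps n_i/4k$, so Lemma~2 gives
\begin{equation}\label{small}
\kappa(D)\le\sigma'|D|\qquad(|D|\le\tau_3).
\end{equation}
If $\ell(\lambda)\le\tau_3$, then by Lemma~1 the minimal $D$ is unique up to
scalars, and $x^{k-1}\lambda=0$ exactly when $D$ divides~$x$.

\textbf{Lemma 3.}
\textsl{For $l\le\tau_3$, the elements of level~$l$ in $\CC$ form a set of
dimension at most $\sigma'l+O(n/p)$.}

\Pf Let $\lambda\in\CC(\Omega)$ have level~$l$, denominators $G_i$, and minimal
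configuration~$D$. Let $\Omega_0$ be the algebraic closure of the field
generated over~$\Fb$ by the $O(n/p)$ poles whose order is divisible by~$p$.
Let $E$ be generated over $\Omega_0$ by $\lambda$ and its finite poles. For a
derivation $\partial$ of $E/\Omega_0$ we have $\partial\lambda\in K(D)$, because
the product of $G_i$ and its radical divides~$D_i^k$. By (\ref{symbol}),
$\partial\lambda$ determines~$\partial$. So $\trdeg E/\Omega_0\le\kappa(D)$,
and (\ref{small}) applies.~~\Qed

The left kernel of the Jacobian matrix of $\CC$ at~$x$ is
$$
J(x)=\{\lambda\in\CC: x^{k-1}\lambda=0\}.
$$
The next result is the heart of the paper. It says that a zero at which
$J(x)$ contains an element of high level is confined to a set of high
codimension.

\textbf{Proposition 2.}
\textsl{For each zero $x\in V(\Omega)$ of~$\CC$ there is a configuration $D$
such that $D^{k-1}$ kills $J(x)$ and
$$
\trdeg\Fb(x)/\Fb\le M-m-\eps|D|/2+O(n/p).
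$$
If $|D|\le\tau_3$, then $\dim J(x)$ may be subtracted from the right-hand side.}

Before proving it we need an inequality about products of subspaces.

\vspace*{1ex}
\textbf{A consequence of Kneser's theorem.}
Let $T$ be a finite set. For subspaces $A,B$ of the algebra $\Omega^T$, let
$AB$ be the span of the products. Suppose $A$ and $B$ have full support, and
let $H=\{h:hAB\subseteq AB\}$. Then \cite[Thm.~3.3]{MZ}
$$
\dim AB\ge\dim A+\dim B-\dim H .
$$
Being a subalgebra, $H$ consists of the functions that are constant on the
blocks of some partition of~$T$.

\textbf{Lemma 4.}
\textsl{Let $T$ be the disjoint union of finite sets $T_i\subset\Omega$.
Let $\Delta,\Lambda\subseteq\Omega^T$ be subspaces of full support. Let
$\WW\subseteq\bigoplus_iV_{b_i}$ have codimension at most~$a$, and regard its
elements as functions on~$T$. Suppose that some $w_0\in\WW$ vanishes nowhere
on~$T$, and that $\sum_{z\in T}u_zv_zw(z)=0$ for all $u\in\Delta$,
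$v\in\Lambda$, $w\in\WW$. Then}
$$
\dim\Delta+\dim\Lambda\le2a+\sum_{i:\ \#T_i>b_i}(\#T_i-b_i/2).
$$

\Pf Let $I$ be the set of indices with $\#T_i>b_i$, and $T'$ the union of the
other~$T_i$. Replace $\WW$ by its image in~$\Omega^T$. This has codimension at
most~$a$ in $\Omega^{T'}\oplus\bigoplus_{i\in I}V_{b_i}$. Let $H$ be the
stabilizer of $\Delta\WW$, and put $U=\WW\cap Hw_0$. Then
$\dim H\WW\ge\dim\WW+\dim H-\dim U$. Kneser's inequality for $\Delta$ and $H\WW$
gives $\dim\Delta\WW\ge\dim\Delta+\dim\WW-\dim U$. Since $\Lambda$ is
orthogonal to $\Delta\WW$,
$$
\dim\Delta+\dim\Lambda\le\sum_{i\in I}(\#T_i-b_i-1)+a+\dim U .
$$
It remains to show that $\dim U\le a+\sum_{i\in I}(b_i/2+1)$.

Choose $u\in\Delta$ and $v\in\Lambda$ vanishing nowhere. For each block $B$
of~$H$ and each $w\in\WW$ we have $\sum_{z\in B}u_zv_zw(z)=0$. Taking $w=w_0$
shows that every block has at least two points. The blocks that meet $T'$
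give independent linear forms on $\Omega^{T'}$ vanishing on
$\WW\cap\Omega^{T'}$, so there are at most $a$ such blocks.

Vanishing on a block is at most one linear condition on~$U$. First impose it
for the blocks that meet~$T'$. Then repeatedly pick a block on which the
remaining space is not zero and impose vanishing there, until nothing
remains. For each $i\in I$ discard the last picked block that meets~$T_i$.
The other picked blocks contain at most $b_i$ points of~$T_i$, since a nonzero
element of $V_{b_i}$ vanishes at those points. So at most
$\#I+\sum_{i\in I}b_i/2$ blocks were picked.~~\Qed

\vspace*{1ex}
\textbf{The configuration attached to a zero.}
Fix a zero~$x$. By a \textsl{root} we mean a root of some nonzero $x_i$,
labeled by~$i$; let $\mu_z$ be its multiplicity. For a set $S$ of roots, let
$D_S$ be the configuration whose $i$-th entry is the largest factor of $x_i$
with all its roots in~$S$, and is zero if $x_i=0$. Put
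$$
J_S=\{\lambda\in\CC: x^{k-1}D_S\lambda=0\}.
$$
Poles of $\lambda_i$ are taken relative to~$x_i^k$, and are counted only when
$x_i\ne0$. Choose $S$ minimal such that all poles of elements of $J_S$ lie
in~$S$. (The set of all roots has this property.) Put $D=D_S$. Then
$J_S=K(D)$, and $D^{k-1}$ kills $J(x)=J_\emptyset$. By minimality:
\begin{equation}\label{minimal}
\hbox{if $S'\subsetneq S$, some element of $J_{S'}\subseteq K(D)$ has a pole in
$S\setminus S'$.}
\end{equation}
In particular every point of $S$ is a pole of some element of~$K(D)$.

There are $O(n/p)$ roots with $k\mu_z+1\ge p$. Let $\Omega_0$ be the algebraic
closure of the field they generate over~$\Fb$. Let $E$ be generated over
$\Omega_0$ by the finite points of~$S$. The derivations of $E/\Omega_0$ form an
$E$-vector space $\Delta$ of dimension $\nu=\trdeg E/\Omega_0$. We identify
$\partial\in\Delta$ with the vector $(\partial z)_{z\in S}$, where
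$\partial\infty=0$. At a point moved by~$\Delta$, all positive integers up to
$k\mu_z+1$ are prime to~$p$.

A derivation of $E(x)/E$ sends $x$ to a multiple of~$D$ in the kernel of the
Jacobian. On the multiples of~$D$ the Jacobian has rank $m-\dim J_S$. Hence
\begin{equation}\label{trdeg}
\trdeg\Fb(x)/\Fb\le M-m+\nu+\kappa(D)-|D|+O(n/p).
\end{equation}
We must bound $\nu+\kappa(D)$. For $\lambda\in K(D)$ and finite $z\in S$ with
label~$i$, write $c_z(\lambda)=c_z(\lambda_i;D_i^k)$. Let $\Lambda$ be the space
of vectors $(c_z(\lambda))_z$.

\textbf{Lemma 5.}
\textsl{Let $\Delta_0$ be a subspace of~$\Delta$, and let $T$ be the
intersection of the supports of $\Delta_0$ and~$\Lambda$. Then the projections
of $\Delta_0$ and of $\Lambda$ to~$T$ both have dimension at least
$\dim\Delta_0$.}

\Pf Let $\Delta'\ne0$ be a subspace of~$\Delta_0$, and $S'$ the set of points
of~$S$ at which $\Delta'$ vanishes. Let $K'$ consist of the $\lambda\in K(D)$
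with $c_z(\lambda)=0$ for all $z\notin S'$. Let $G$ be the tuple of least common
denominators of~$K'$, with multiplicities~$g_z$. Since $E$ is infinite, some
$\lambda\in K'$ defined over~$E$ has order $g_z$ at every~$z$. As
$K'\supseteq J_{S'}$, by (\ref{minimal}) it has a pole outside~$S'$.

Let $T'$ be the set of $z\notin S'$ with $g_z=k\mu_z-1$. For
$\partial\in\Delta'$, formulas (\ref{diff}) and (\ref{symbol}) show that
$\partial\lambda\in K(D)$ and
$$
c_z(\partial\lambda)=u_z\,\partial z\quad(z\in T'),\qquad
c_z(\partial\lambda)=0\quad(z\notin S'\cup T'),
$$
with $u_z\ne0$ independent of~$\partial$. The set $T'$ is not empty.
Otherwise $\partial\lambda$ would always lie in~$K'$, and yet for some
$\partial$ it has order $g_z+1$ at a pole outside~$S'$. Note that
$T'\subseteq T$.

Start with $\Delta'=\Delta_0$, pass to the subspace that vanishes on~$T'$, and
repeat until $\Delta'=0$. The projection of $\Delta_0$ to the union of the sets
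$T'$ is then injective. The vectors $(c_z(\partial\lambda))$ found at one stage
vanish on all the later sets~$T'$, and their rank on the current $T'$ is the
drop in $\dim\Delta'$. These ranks add up to $\dim\Delta_0$.~~\Qed

Call an index $i$ with $x_i\ne0$ \textsl{large} if $\deg D_i>n_i/2$, and
\textsl{small} otherwise. Let $D'$ be obtained from $D$ by replacing the large
entries by zero. Let $\Delta_0\subseteq\Delta$ be the subspace that vanishes at
all points with small label, and put $\nu_0=\dim\Delta_0$. We treat the two
kinds of index separately.

\textbf{Lemma 6.}
$\displaystyle
\nu_0\le\kappa(D')-\kappa(D)+\sum_{i\ \rm large}(\deg D_i-n_i/2).$

\Pf For large $i$ write $x_i=D_iy_i$ and $b_i=k(n_i-\deg D_i)$. The map
$\lambda\mapsto(D_i^k\lambda_i)$ from $K(D')$ to
$\bigoplus_{i\ \rm large}W_{b_i}$ has rank $a=\kappa(D')-\kappa(D)$. Let
$\WW\subseteq\bigoplus V_{b_i}$ be the annihilator of its image. Because $x$
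is a zero, $\WW$ contains $w_0=(y_i^k)$, which vanishes at no point of~$S$ with
large label.

If $\partial\in\Delta_0$ and $\lambda\in K(D)$ is defined over~$E$, then
$\partial\lambda\in K(D')$. By (\ref{diff}),
$$
\sum_zk\mu_z\,(\partial z)\,c_z(\lambda)\,w(z)=0\qquad(w\in\WW).
$$
Only the set $T$ of Lemma~5 contributes to this sum. We absorb the nonzero
factors $k\mu_z$ into $\Lambda$ and apply Lemmas~4 and~5. For large $i$ we have
$\#T_i-b_i/2\le2\deg D_i-n_i$, and the right side is positive. So
$2\nu_0\le2a+\sum_{i\ \rm large}(2\deg D_i-n_i)$.~~\Qed

For a configuration $A$ whose nonzero entries have $\deg A_i\le n_i/2$, put
$$
\varphi(A)=2\sigma\sum_{A_i\ne0}\deg A_i+\sigma\sum_{A_i=0}(n_i+1).
$$
Lemma~2 gives $\kappa(A)\le\varphi(A)$. For $D'$ we can add the motion of the
roots to the left-hand side.

\textbf{Lemma 7.}
$\kappa(D')+\nu-\nu_0\le\varphi(D')+s$.

\Pf Choose $\lambda\in K(D')$, defined over~$E$, with the largest possible order
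at every point of~$S$ with small label. All these orders are positive. By
(\ref{symbol}), $\partial\lambda\in K(D')$ only if $\partial\in\Delta_0$. So the
span $K^*$ of $K(D')$ and the $\partial\lambda$ has dimension at least
$\kappa(D')+\nu-\nu_0$.

For small $i$ write $D_i=C_iB_i$, where the roots of $C_i$ are those defined
over~$\Omega_0$. Number the small indices with $\deg B_i>0$ as $1,\ldots,f$, in
increasing order of
$$
h_i=\frac{n_i-\deg C_i}{2\deg B_i}\ \ge1 .
$$
For $0\le j\le f$ let $A^{(j)}$ be the configuration that is $C_i$ at the small
indices other than $1,\ldots,j$, and zero elsewhere. The spaces
$K^*_j=K^*\cap K(A^{(j)})$ increase to $K_f^*=K^*$. Put
$a_j=\kappa(A^{(j)})-\kappa(A^{(j-1)})$. We claim that
\begin{equation}\label{step}
\dim K^*_j/K^*_{j-1}\le a_j/h_j .
\end{equation}

Fix $j$, write $B=B_j$ and $h=h_j$, and let $R$ be the radical of~$B$. The map
$\xi\mapsto\bar\xi=C_j^k\xi_j$ sends $K(A^{(j)})$, with kernel $K(A^{(j-1)})$,
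onto a space $Q\subseteq W_N$, where $N=2kh\deg B$. This space has
dimension~$a_j$ and is defined over~$\Omega_0$. Let $Q_e$ be the part of $Q$
killed by $B^kR^e$, and put $\beta=\dim Q_0$.

By (\ref{diff}), each $\xi\in K_j^*$ has $B^k\bar\xi=\sum_zv_z(\xi)\,\ev_z$,
summed over the roots of~$B$. The vector $v(\xi)$ is obtained from a vector in
$\Delta\otimes\Omega$ by multiplying each coordinate by a fixed scalar.
Let $\gamma$ be the rank of $\xi\mapsto v(\xi)$ on~$K_j^*$, and let $T$ be the
support of its image. Then
$$
\dim K_j^*/K_{j-1}^*\le\beta+\gamma\le\dim Q_1 ,
$$
and $\Delta$ has rank at least $\gamma$ on~$T$. Choose $\xi\in K_j^*$ over~$E$
with $v_z(\xi)\ne0$ for all $z\in T$. Then $\bar\xi$ has order $k\mu_z+1$ at
these points. Each $\partial\bar\xi$ lies in~$Q_2$, and (\ref{symbol}) with
$G=B^kR$ shows that they span at least $\gamma$ dimensions modulo~$Q_1$. Thus
$\dim Q_e\ge\beta+e\gamma$ for $e=0,1,2$.

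Every root of $B$ is transcendental over~$\Omega_0$. So automorphisms of
$\Omega/\Omega_0$ give as many pairwise coprime conjugates of~$B$ as we like,
and they preserve~$Q$. Let $u,v\ge0$ be integers with $v\le2u$ and $2u+v\le4h$.
Take $u$ such conjugates, with exponents $e\in\{0,1,2\}$ that add up to~$v$.
The corresponding forms $B^kR^e$ have total degree at most
$(ku+v)\deg B\le N$. By Lemma~1 their kernels are independent, so
$$
a_j\ge u\beta+v\gamma .
$$
Some convex combination of admissible pairs $(u,v)$ is at least $(h,h)$ in both
coordinates. The following pairs suffice:
$$
\begin{array}{c|c|c|c|c}
1\le h\le\frac54&\frac54\le h\le\frac32&\frac32\le h\le2&2\le h\le\frac94&
h\ge\frac94\\[.5ex]\hline
(1,2),(2,0)&(1,2),(2,1)&(2,2)&(2,3),(3,2)&(\lceil h\rceil,\lceil h\rceil)
\end{array}
$$
Hence $a_j\ge h(\beta+\gamma)$, which proves (\ref{step}).

It follows that $\dim K^*\le\kappa(A^{(0)})+\sum_ja_j/h_j$. Since
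$1\le h_1\le\cdots\le h_f$, the right side is a convex combination of the
numbers $\kappa(A^{(j)})$. Replacing each of them by $\varphi(A^{(j)})$ gives
\begin{align*}
\dim K^*&\le\varphi(A^{(0)})+\sum_j\frac{\sigma(n_j+1-2\deg C_j)}{h_j}\\
&\le\varphi(A^{(0)})+\sum_j(2\sigma\deg B_j+1)\ \le\ \varphi(D')+s.\quad\Qed
\end{align*}

We can now prove Prop.~2. Lemmas~6 and~7 give
$$
\nu+\kappa(D)-|D|\le\varphi(D')+\sum_{i\ \rm large}(\deg D_i-n_i/2)-|D|+s .
$$
On the right, a small index contributes $-\eps\deg D_i$, a large one
$\sigma(n_i+1)-n_i/2$, and one with $x_i=0$ contributes $(\sigma-1)(n_i+1)$.
So the right side is at most $-\eps|D|/2+2s$, and (\ref{trdeg}) gives the first
assertion.

For the second, note that every $c_z$ vanishes on $J(x)$. Lemma~5, applied to
all of~$\Delta$, gives $\nu\le\kappa(D)-\dim J(x)$. If $|D|\le\tau_3$, then
(\ref{small}) yields $\nu+\kappa(D)-|D|\le-\eps|D|/2-\dim J(x)$.~~\Qed\,\Qed

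\head{The number of zeros}

We write $f\lesssim g$ for $f\le q^{O(n/\log p)}g$. This absorbs factors
$e^{O(n)}$, $q^{O(n/p)}$ and $q^{O(1)}$.

\textbf{Two counting lemmas.}
We use the following results. Let $X$ be a projective complete intersection of
dimension~$e$ whose singular locus has dimension at most~$d$. Then the \'etale
cohomology of~$X$ agrees with that of $\mathbf{P}^e$ in degrees above $e+d+1$
(Katz's appendix to \cite{Hooley}; also \cite[\S3]{GL}). The eigenvalues of
Frobenius on $H^i_c$ have absolute value at most $q^{i/2}$ \cite{Deligne}.
The compactly supported Betti numbers of the zero set of $m$ polynomials of
degree at most~$k$ in $\mathbf{A}^M$ add up to at most $3(k+2)^{M+m}$
\cite[Thm.~12]{Katz}.

\textbf{Lemma 8.}
\textsl{Let $\Phi_1,\ldots,\Phi_m$ be forms of degree~$k$ on a space $V$ of
dimension $M=O(n)$ over~$\Fq$. Suppose that the common zeros at which their
Jacobian has rank less than~$m$ form a cone of dimension at most $M-m-w$.
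Let $U\subseteq V$ be a rational subspace of codimension $u\le(w-3)/2$. Then the
number of rational common zeros on any rational coset of~$U$ is
$q^{M-u-m}(1+\theta)$, with $|\theta|\lesssim q^{u-w/2}$.}

\Pf Let $d$ be the dimension of the singular cone, and $d'$ that of the
singular cone of the forms restricted to~$U$. The usual argument on tangency
gives $d'\le d+u$, as follows. Consider the pairs $(x,\lambda)$ in
$\mathbf{P}(U)\times\mathbf{P}^{m-1}$ such that $x$ is a zero and
$\sum\lambda_j\,d\Phi_j(x)$ vanishes on~$U$. Impose $d$ general linear
conditions on~$x$, so that $x$ avoids the first cone. If $d'>d+u$, a set of
dimension at least~$u$ remains. The vanishing of $\sum\lambda_j\,d\Phi_j(x)$ on
all of~$V$ amounts to $u$ more equations of ample bidegree $(k-1,1)$. These
would have a solution, a contradiction.

Put $e=M-u-m$ and $w'=w-2u\ge3$, so that $d'\le e-w'$. Homogenize the equations
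on the coset, obtaining a projective scheme~$X$. Its section $X_\infty$ at
infinity is cut out by the restricted forms. So $X_\infty$ is a complete
intersection of dimension $e-1$, with singular locus of dimension at most
$e-w'-1$. Hence $X$ is a complete intersection of dimension~$e$, with singular
locus of dimension at most $e-w'$. By the quoted results and the trace
formula,
$|\#X(\Fq)-\#X_\infty(\Fq)-q^e|\lesssim q^{e-w'/2}$.~~\Qed

\textbf{Lemma 9.}
\textsl{Consider an open subset of the zero set of $O(n)$ polynomials of degree
$O(1)$ over~$\Fb$, in any number of variables $(A,x,y)$. Let $I$ be a union of
some of its irreducible components. Then the number of $\Fq$-rational $A$ for
which the fiber $I_A$ projects onto a nonempty set of dimension at least~$j$ in
the variables~$x$ is $\lesssim q^{\dim I-j}$.}

\Pf Impose $j$ general affine-linear conditions on~$x$. The resulting set has
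dimension at most $\dim I-j$, and it meets each of the finitely many fibers in
question. By B\'ezout's inequality \cite{Heintz}, the degrees of its components
add up to $e^{O(n)}$. The same bounds on dimension and degree hold for the
closure of its projection to the variables~$A$. A closed set of dimension~$d$
and degree~$g$ has at most $gq^d$ points with coordinates in~$\Fq$.~~\Qed

\vspace*{1ex}
\textbf{Major arcs.}
Let $\CC$ be the system given by Prop.~1. Put
$$
c=\lfloor\eps\tau_3/8\rfloor,\qquad\tau_2=c/2,\qquad
\tau_1=\min(\eps\tau_2/8k,\ \delta n).
$$
Each of these is at least a positive multiple of~$n$ that does not depend
on~$q$. Fix a nontrivial additive character $\psi$ of~$\Fq$, and put
$$
S(\lambda)=q^{-M}\sum_{x\in V(\Fq)}\psi(\lambda(x^k)).
$$
Every system $\CC'\subseteq\CC$ has exactly
\begin{equation}\label{count}
q^{M-\dim\CC'}\sum_{\lambda\in\CC'(\Fq)}S(\lambda)
\end{equation}
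rational zeros. Let $\Maj$ be the set of $\lambda\in\CC(\Fq)$ with
$\ell(\lambda)\le\tau_1$.

\textbf{Proposition 3.}
\textsl{We have $\sum_{\lambda\in\Maj}|S(\lambda)|\lesssim1$ and
$\bigl|\sum_{\lambda\in\Maj}S(\lambda)\bigr|\gtrsim1$.}

\Pf If $\ell(\lambda)\le\tau_3$, the denominator of $\lambda_i$ has degree at
most~$n_i$. Then $S(\lambda)$ is a product of normalized complete sums, one for
each prime power $\pi^e$ in each denominator. In this range $S$ is
multiplicative, and $\ell$ is additive, over primary components.

The complete sum is at most $k|\pi|^{-1/2}$ in absolute value if $e=1$, where
$|\pi|=q^{\deg\pi}$. It equals $|\pi|^{-1}$ if $2\le e\le k$. If $e>k$ it is
$|\pi|^{-1}$ times a sum of the same kind modulo $\pi^{e-k}$. So it is at most
$k|\pi|^{-\lceil e/(k-1)\rceil/2}$ in all cases, and
$|S(\lambda)|\le(kq^{-1/2})^{\ell(\lambda)}$. By Lemmas~3 and~9 (with the minimal
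configuration as auxiliary variables),
\begin{equation}\label{shell}
\sum_{\ell(\lambda)=l}|S(\lambda)|\lesssim q^{-\eps l/4}\qquad(l\le\tau_3).
\end{equation}
This proves the first assertion.

For each irreducible form $\pi$ over~$\Fq$, up to scalars, let $\Maj_\pi$ be the
set of nonzero $\pi$-primary elements of~$\Maj$. Put
$b_\pi=\sum_{\lambda\in\Maj_\pi}|S(\lambda)|$. By stability $\Maj_\pi$ has at most
$(l+1)^sq^{\sigma l}$ elements of level~$l$. Hence, as $q$ is large,
$$
b_\pi\le\sum_{l\ge1}(l+1)^sk^lq^{-\eps l/2}\le1/2 .
$$
Expand the finite product
$\mathfrak{S}=\prod_\pi(1+\sum_{\lambda\in\Maj_\pi}S(\lambda))$. Since $\CC$ splits
to degree~$k\tau_1$, the terms of total level at most $\tau_1$ add up to
$\sum_{\lambda\in\Maj}S(\lambda)$. The factors of any other term can be grouped
into one or more batches of total level in $(\tau_1,2\tau_1]$ and a remainder of
level at most~$\tau_1$. By (\ref{shell}), the absolute values of these other
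terms add up to $\lesssim q^{-\eps\tau_1/4}$. In particular
$\prod(1+b_\pi)\lesssim1$, so
$$
|\mathfrak{S}|\ge\prod_\pi(1-b_\pi)\ge\prod_\pi(1+b_\pi)^{-2}\gtrsim1 .
$$
For large $p$ this outweighs the other terms.~~\Qed

\vspace*{1ex}
\textbf{Minor arcs.}
Lemma~8 cannot be applied to $\CC$ itself, because elements of low level
produce singular points of low codimension. We apply it to a random subsystem,
which seldom contains more than one line of such elements.

\textbf{Proposition 4.}
\textsl{If $m\ge4c$, then
$\bigl|\sum_{\lambda\in\CC(\Fq)\setminus\Maj}S(\lambda)\bigr|
\lesssim q^{-\eps\tau_1/4}$.}

\Pf Choose an $\Fq$-linear map $A:\CC\to\Fq^c$ uniformly at random, and put
$\CC_A=\ker A$. Let $T(A)$ be the sum of $S(\lambda)$ over
$\CC_A(\Fq)\setminus\Maj$. The sum to be estimated is $q^c\,\mathbf{E}\,T(A)$.
The system $\CC_A$ is stable. So Prop.~2, Lemma~9, (\ref{count}) and Prop.~3
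give $|T(A)|\lesssim1$ for every~$A$.

For $\tau\in\{\tau_1,\tau_2\}$, let $X_\tau(A)$ consist of $0$ and those zeros $x$
of~$\CC_A$ over~$\Fb$ for which $x^{k-1}\lambda=0$ for some
$\lambda\in\CC_A(\Fb)$ of level greater than~$\tau$. Define the \textsl{margin}
of a subset of~$V$ to be $M-m+c$ minus its dimension, and let $w_\tau(A)$ be the
margin of $X_\tau(A)$. We first show that, counting only surjective~$A$,
\begin{equation}\label{mean}
\mathbf{E}\,q^{-w_\tau(A)/2}\lesssim q^{-c-\eps\tau/4}.
\end{equation}
It is enough to prove this for each of $n^{O(1)}$ pieces that cover $X_\tau(A)$.
By Prop.~2 for~$\CC_A$, the origin and the points that come from levels above
$\tau_3$ have margin at least $\eps\tau_3/2-O(n/p)\ge4c-O(n/p)$. This is
more than enough.

Now fix a level $l\in(\tau,\tau_3]$, and fix the degrees of the entries of the
minimal configuration. Let $I$ be the set of $(A,x,b,\lambda,D)$ in which
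$\lambda$ has level~$l$ and minimal configuration $D$ with these degrees, $b$ is a
linear form on~$\Fb^c$, and
$$
x^{k-1}\lambda=0,\qquad A\lambda=0,\qquad
\xi(x^k)=b(A\xi)\ \hbox{ for all }\xi\in\CC .
$$
The last condition holds for some $b$ exactly when $x$ is a zero of~$\CC_A$.
We apply Lemma~9 to two parts of~$I$. For each part, $w(A)$ will denote the
margin of the set of $x$ in its fiber over~$A$, and is infinite if that fiber is
empty. We omit terms $O(n/p)$ from dimensions.

\textit{The part with $b\ne0$.} Here $\lambda$ has at most $\sigma'l$ parameters
by Lemma~3, then $x$ has $M-l$, and $b$ has~$c$. Given these, $A$ satisfies at
least $m+c-1$ independent affine-linear conditions. So this part has dimension
at most $mc+M-m-(1-\sigma')l$, and
$$
\Pr(w(A)\le u)\lesssim q^{u-c-(1-\sigma')l}.
$$
The pairs $(A,\lambda)$ form a set of dimension at most $mc-c+\sigma'l$, so the
same probability is also $\lesssim q^{\sigma'l-c}$. The geometric mean of the two
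bounds gives
\begin{equation}\label{tail}
\Pr(w(A)\le u)\lesssim q^{u/2-c-\eps l/4}.
\end{equation}

\textit{The part with $b=0$.} Here $x$ is a zero of~$\CC$ and $\lambda\in J(x)$.
Apply Prop.~2 for $\CC$ at the generic point of each component. The
configuration that it provides has size at least~$l$. If the size
exceeds~$\tau_3$, then all the $x$ on that component lie in a set of margin at
least~$4c$. On the other components the pairs $(x,\lambda)$ have at most
$M-m-\eps l/2$ parameters, and $A$ has $mc-c$. For the union of these components,
$\Pr(w(A)\le u)\lesssim q^{u-2c-\eps l/2}$. The geometric mean of this and the
bound~$1$ is again (\ref{tail}).

Multiplying (\ref{tail}) by $q^{-u/2}$ and summing over the $O(n)$ possible
values of~$u$ proves (\ref{mean}). We now divide the maps $A$ into three classes.

(i) $A$ is not surjective, or $\CC_A(\Fb)$ contains two independent elements of
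level at most~$\tau_2$. The first event has probability at most
$q^{c-m}\le q^{-3c}$. The second has probability $\lesssim q^{\tau_2-2c}$, by
Lemmas~3 and~9. So this class contributes $\lesssim q^{-c/2}$ to
$q^c\,\mathbf{E}\,|T(A)|$.

(ii) $A$ is not in class~(i), and $\CC_A(\Fb)$ has no nonzero element of level at
most~$\tau_1$. Then $X_{\tau_1}(A)$ is the whole singular cone of~$\CC_A$.
Lemma~8 with $U=V$ gives $|T(A)|\lesssim q^{-w_{\tau_1}(A)/2}$. (If the margin is
too small for Lemma~8, this follows from $|T(A)|\lesssim1$. The same remark
applies to the next class.) By (\ref{mean}) the contribution is
$\lesssim q^{-\eps\tau_1/4}$.

(iii) In the remaining case, the elements of $\CC_A(\Fb)$ of level at
most~$\tau_2$ form a single line, and their level is at most~$\tau_1$. Being
unique, this line is spanned by some $\lambda_0\in\Maj$. Let $\CC'$ be a rational
complement to it in~$\CC_A$. The singular cone of~$\CC'$ meets the hypersurface
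$\lambda_0(x^k)=0$ inside $X_{\tau_2}(A)$, so its dimension is at most
$\dim X_{\tau_2}(A)+1$.

Let $U$ be the space of multiples of the denominators of~$\lambda_0$. It has
codimension at most $k\tau_1$, and $\lambda_0(x^k)$ is constant on each of its
cosets. Apply Lemma~8 to $\CC'$ on the cosets where this constant is zero.
The proportion of such cosets is $q^{-1}\sum_{a\in\Fq}S(a\lambda_0)$. So by
(\ref{count}) the main terms account for exactly the sum over
$\CC_A(\Fq)\cap\Maj$, and
$$
|T(A)|\lesssim q^{k\tau_1-w_{\tau_2}(A)/2}.
$$
By (\ref{mean}) the contribution is
$\lesssim q^{k\tau_1-\eps\tau_2/4}\le q^{-\eps\tau_2/8}$.

All three contributions are $\lesssim q^{-\eps\tau_1/4}$.~~\Qed\,\Qed

\vspace*{1ex}
\textbf{Small fractional parts.}
Putting the pieces together gives our main result.

\textbf{Theorem 1.}
\textsl{For all $k\ge2$, $r,s\ge1$ and $\eps>0$ there is $p_0$ with the following
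property. Let $\Fq$ have characteristic at least~$p_0$, and let
$n\ge n_0(q,k,r,s,\eps)$. Then for any forms (\ref{forms}) with coefficients in
$\Fq((1/t))$ there is a nonzero $x\in\Fq[t]^s$ with $\deg x_i\le n$ and}
$$
\|F_j(x)\|\le q^{-(s/2r-\eps)n}\qquad(1\le j\le r).
$$

\Pf After changing~$\eps$, it suffices to find a nonzero rational zero of the
system $\CC$ of Prop.~1. If $m<4c$, then $km<M$ and Chevalley's theorem gives
one. Otherwise (\ref{count}) and Props.~3 and~4 show that for large~$p$ the
number of rational zeros is $\gtrsim q^{M-m}$. Since
$M-m\ge M/2\ge\eps n/4$, this number exceeds~$1$ for large~$p$.~~\Qed\,\Qed

The matching upper bound comes from the classical device of binary forms with
no nontrivial zero modulo a prime.

\textbf{Theorem 2.}
\textsl{Suppose $s\ge2$ and $p\nmid k$. For all large~$n$ there are forms
(\ref{forms}) such that every nonzero $x\in\Fq[t]^s$ with $\deg x_i\le n$ has}
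$$
\max_j\|F_j(x)\|\ge q^{-sn/2r-sk}.
$$

\Pf Let $l$ be a prime factor of~$k$, and let $d$ be the least multiple of $l-1$
that exceeds $n/2r$. Then $l$ divides $q^d-1$. Choose $rs$ distinct monic
irreducibles $\pi_{ji}$ of degree~$d$, and for each of them a polynomial $a_{ji}$
that is not a $k$-th power modulo~$\pi_{ji}$. With $x_{s+1}=x_1$, put
$$
F_j(x)=\sum_{i=1}^s\frac{x_i^k-a_{ji}x_{i+1}^k}{\pi_{ji}} .
$$
If every $F_j(x)$ is a polynomial, then each $\pi_{ji}$ divides both $x_i$ and
$x_{i+1}$. Each $x_i$ then has a divisor of degree $2rd>n$, so $x=0$. Otherwise
some $\|F_j(x)\|$ is at least $q^{-sd}$, and $d\le n/2r+k$.~~\Qed\,\Qed

Theorem~1 also applies to equations, for which the Tsen--Lang theorem requires
more than $rk^2$ variables.

\textbf{Corollary.}
\textsl{Let $s>2rk$ and $\eps>0$, and let $p$ be large in terms of $k,r,s,\eps$.
Any $r$ additive forms of degree~$k$ in $s$ variables, with coefficients in
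$\Fq[t]$ of degree at most~$H$, have a common nonzero zero in $\Fq[t]^s$ with
$$
\deg x_i\le\Bigl(\frac{2r}{s-2rk}+\eps\Bigr)H+O_{q,k,r,s,\eps}(1).
$$
For $s=2rk$ there need be no nonzero common zero.}

\Pf Apply Thm.~1, with a smaller~$\eps$, to the forms divided by $t^{H+kn+1}$.
A nonzero value of one of these has fractional part at least $q^{-(H+kn+1)}$.
So the solution is a common zero once $(s/2r-\eps)n>H+kn+1$. For the last
assertion take $r$ copies, in disjoint sets of variables, of
$\sum_{j=0}^{k-1}\pi^j(x_j^k-ay_j^k)$, where $a$ is not a $k$-th power modulo the
irreducible~$\pi$.~~\Qed

\head{Open questions}

\textbf{A single field.}
Is $\Theta_q(k,r,s)$ exactly $s/2r$ for $s\ge2$ once $q$ is large and prime
to~$k$? Our loss has two sources. One is the factor $e^{O(n)}$ from Betti numbers
and degrees, which needs only $q$ to be large. The other is the $O(n/p)$ roots of
high multiplicity, whose motion derivations cannot detect. Removing the second
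would already give the limit $s/2r$ as $q\to\infty$ in each characteristic that
does not divide~$k$.

\vspace*{1ex}
\textbf{Arbitrary systems.}
Propositions~2 and~4 hold for every stable system. The shape of the forms
(\ref{forms}) was used only to split the singular series into local factors.
For large~$p$, does every system with $m\le(1/2-\eps)M$ have a nonzero rational
zero?

\vspace*{1ex}
\textbf{The integers.}
The construction in Thm.~2 works equally well with rational primes. It is
natural to ask whether $s/2$ is the true exponent for one real additive form
when $2\le s\le2k$. Our proof differentiates roots of polynomials, and we know no
substitute for this over the integers.

\end{document}
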